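\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\origin}{\mathfrak{o}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Lai solitons as singularity models]{Lai solitons as singularity models of the Ricci flow on $\mathbb{R}^{n+2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
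We consider finite time singularities of complete Ricci flows on $\R^{n+2}$, with $n\geq 2$, whose curvature operator is bounded and positive. Lai found a family of noncollapsed, positively curved steady solitons which are not rotationally symmetric, indexed by the ratio $\alpha\in(0,1)$ of the Ricci eigenvalues at the tip. We prove that for every $\alpha$ a soliton of this kind is a Type-II singularity model. In fact we construct a single flow whose blow-ups at a single point include solitons of all ratios, the Bryant soliton, and the product of a line with the Bryant soliton of one dimension less. As a corollary, the Type-II blow-up of a Ricci flow at a fixed point need not be unique in any dimension greater than three.
\end{abstract}
\maketitle
{\small\noindent\textbf{\textit{Keywords---}} Ricci flow; Steady solitons; Type-II singularities; Non-uniqueness of blow-ups.}

\section{Introduction}
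Let $(M,g(t))_{0\leq t<T}$ be a complete solution of the Ricci flow $\partial_{t}g=-2\Ric$, with curvature bounded on compact time intervals and with finite maximal time $T$. The singularity is of \emph{Type-II} when $(T-t)\lvert\Rm\rvert$ is unbounded \cite{formation}. If $t_{j}\nearrow T$ and $\lambda_{j}\doteq R(p_{j},t_{j})\to\infty$, then a smooth pointed limit of
\begin{equation}\label{rescaling}
\bigl(M,\ \lambda_{j}\,g(t_{j}+t/\lambda_{j}),\ p_{j}\bigr),\qquad t\leq 0,
\end{equation}
is called a \emph{singularity model}. Noncollapsed steady solitons are the natural candidates for models of Type-II singularities \cite{eternal,perelman}, and a basic problem is to decide which of them actually occur.

In dimension three the only candidate is the Bryant soliton \cite{bryant,brendle}. It occurs in every dimension from three on. Gu and Zhu \cite{guzhu} found Type-II singularities on spheres, Angenent, Isenberg and Knopf \cite{aik} constructed examples modelled on the Bryant soliton, and Wu \cite{wu} did the same on Euclidean space. Di Giovanni \cite{digiovanni} then showed that this soliton appears in all rotationally symmetric flows which are cylindrical at infinity and contain no minimal hyperspheres, thereby proving a conjecture of Chow and Tian on standard solutions. Without a sign on the curvature other models are possible, such as the Eguchi-Hanson metric \cite{appleton}.

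From dimension four on there are more positively curved candidates. Throughout the paper $n\geq 2$ and $G\doteq\mathbb{Z}_{2}\times O(n+1)$.

\begin{definition}
Let $\alpha\in(0,1)$. A \emph{Lai soliton of ratio $\alpha$} is a complete, $\kappa$-noncollapsed, $G$-invariant steady gradient Ricci soliton on $\R\times\R^{n+1}$ with positive curvature operator, whose Ricci eigenvalues at the origin are $(\alpha\lambda,\lambda,\dots,\lambda)$ for some $\lambda>0$.
\end{definition}

Lai \cite{lai} proved that such solitons exist for every $\alpha$. Haslhofer \cite{haslhofer} conjectured a list of all four-dimensional $\kappa$-solutions, whose steady members are Lai's family, the Bryant soliton, and the product of a line with the three-dimensional Bryant soliton. Recent works on asymptotically cylindrical ancient solutions include \cite{brendlenaff,hebbar,ddsz,bamlerlai}. These describe the ancient solutions themselves. To our knowledge it has remained open whether a Lai soliton can arise from a finite time singularity, and in dimension at least three no positively curved steady soliton other than Bryant's was known to do so. Our main result shows that all ratios arise, and that one flow suffices.

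\begin{theorem}\label{main}
For every $n\geq 2$ there is a complete $G$-invariant metric on $\R^{n+2}$ with bounded positive curvature operator whose Ricci flow develops a global Type-II singularity at some $T<\infty$ with the following property. For every $\alpha\in[0,1]$ there are times $t_{j}\nearrow T$ such that the rescaled flows \eqref{rescaling}, based at the origin, converge in the Cheeger-Gromov sense to
\begin{itemize}
\item[(i)] the product of $\R$ with the $(n+1)$-dimensional Bryant soliton, if $\alpha=0$;
\item[(ii)] a Lai soliton of ratio $\alpha$, if $0<\alpha<1$;
\item[(iii)] the $(n+2)$-dimensional Bryant soliton, if $\alpha=1$.
\end{itemize}
\end{theorem}

Here \emph{global} means that the scalar curvature diverges at every point. The curvature is bounded on $[0,t]$ for each $t<T$, so $T$ is the first singular time. The ratio of a Lai soliton is an invariant of its homothety class, because the origin is the only maximum point of the scalar curvature. Hence we obtain:

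\begin{corollary}\label{nonunique}
In every dimension greater than three there is a complete Ricci flow with positive curvature operator whose blow-ups at one fixed point, normalized by the scalar curvature at that point, subconverge to uncountably many pairwise non-homothetic steady solitons as the first singular time is approached.
\end{corollary}

Several limits of one singularity are familiar when the base points or the scales are varied \cite{aik,appleton}. In Corollary \ref{nonunique} only the sequence of times varies. By contrast, standard solutions with a tip converge to the Bryant soliton along every sequence of times \cite[Corollary 1.5]{digiovanni}.

The starting point is the strategy of \cite{digiovanni}, in which everything is read off from the radius $\phi$ of the spherical orbits. An upper bound for $\phi$ forces a singularity. A definite growth of $\phi$ prevents one, by Perelman's theorem that $\kappa$-solutions have zero asymptotic volume ratio. In the absence of necks the singularity reaches the origin, where it is of Type-II and Hamilton's rigidity theorem produces a steady soliton. We carry this out when the orbit space is a surface, with concavity of $\phi$ in place of monotonicity.

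The second direction in the orbit space gives a free parameter. We attach to the initial data a cone of length $v$ and width $\ell$, along which the tip then travels. A narrow cone produces the Bryant soliton and a wide cone produces a limit which splits off a line, so the ratio takes every intermediate value. The main point is to show that \emph{all} the intermediate limits are steady. We do so by computing the curvature of the tip from its speed (Proposition \ref{speed}). Infinitely many cones are then combined by Minkowski addition, which keeps the curvature bounded before time $T$.

Several ingredients have precedents. The continuity argument in the eigenvalue ratio is used for solitons in \cite{himw,lai} and for ancient ovals in \cite{haslhofer}. Convex hypersurfaces serve as initial data with prescribed behaviour at infinity in \cite{cw}. Convergence to a translating soliton is deduced from a Harnack inequality and a known average speed in \cite{ccd}, for the Gauss curvature flow. Oscillating solutions built by successive changes of the data near infinity appear in \cite{py} for a semilinear heat equation.

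\subsection*{Outline.} Section 2 introduces the initial data and collects the evolution equations and the known results we use. In Section 3 we give a criterion for a blow-up to be steady, a lower bound for the lifespan, and a pinching estimate for data of bounded width. In Section 4 we study the flow along one long cone. Section 5 contains the proof of Theorem \ref{main}.

\section{Preliminaries}
Write the points of $\R^{n+3}$ as $(x,y,z)\in\R\times\R\times\R^{n+1}$ and let $\pi(x,y,z)\doteq(x,y)$. The group $G$ acts by reflecting $y$ and by orthogonal maps of $z$. Let $\Gamma\doteq\{(x,0,0):x\geq 0\}$, and let $\C$ be the family of closed convex $G$-invariant sets $E$ with
\[
\Gamma\subset E\subset\{x\geq 0,\ \lvert z\rvert\leq 1\}.
\]
Convergence of convex sets is meant in the local Hausdorff sense, and $+$ denotes Minkowski addition.

Fix a smooth radial function $\eta\geq 0$ of integral one, supported in the ball of radius $1/4$. For a closed convex set $E$ put
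\[
F_{E}\doteq\eta\ast\dist(\cdot,E),\qquad M_{E}\doteq\{F_{E}=1\}.
\]
The function $F_{E}$ is convex, it differs from $\dist(\cdot,E)$ by at most $1/4$, and its derivatives are bounded independently of $E$. Convexity gives $\lvert\nabla F_{E}\rvert\geq 3/5$ on $M_{E}$. Thus $M_{E}$ is a complete convex hypersurface. Its induced metric has $\Rm\geq 0$, and the derivatives of its curvature and its injectivity radius satisfy bounds independent of $E$. If $E_{j}\to E$ then $M_{E_{j}}\to M_{E}$ locally smoothly.

For $E\in\C$ the convex body $\{F_{E}\leq 1\}$ is unbounded in the positive but not in the negative $x$-direction, so $M_{E}$ is diffeomorphic to $\R^{n+2}$. It has a unique $G$-fixed point $\origin$, the \emph{origin}. We denote by $(M_{E},g(t))_{0\leq t<T(E)}$ the maximal bounded curvature Ricci flow starting at the induced metric \cite{shi}. It is unique \cite{chenzhu}, hence $G$-invariant, and it has $\Rm\geq 0$. In particular lengths do not increase in time.

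Let $\chi(\lvert z\rvert)\doteq\eta\ast\lvert z\rvert$. The function $\chi$ is smooth and nondecreasing, with $\chi'>0$ on $(1/4,\infty)$. For $r\in[0,1]$ define
\[
\rho(r)\doteq\chi^{-1}(1+r)<3,\qquad \tau(r)\doteq\frac{\rho(r)^{2}}{2(n-1)}.
\]
If $E=\R^{2}\times\bar{B}_{r}$, then $M_{E}$ is the cylinder $\R^{2}\times S^{n}$ of radius $\rho(r)$, whose lifespan is $\tau(r)$. The function $\tau$ is smooth and $\tau'>0$. Comparing $\dist(\cdot,E)$ with $\lvert z\rvert-r$ we also see that, for any $E$ and $q\in M_{E}$,
\begin{equation}\label{radiusbound}
\lvert z\rvert\leq r\ \text{ on } E\cap B(q,2)\quad\Longrightarrow\quad\lvert z(q)\rvert\leq\rho(r).
\end{equation}

\subsection{Derived equations.}
Let $\Sigma\doteq M_{E}\cap\{z=(z_{1},0,\dots,0),\ z_{1}\geq 0\}$. By symmetry
\[
g(t)=g_{\Sigma}(t)+\phi^{2}\hat{g},
\]
where $\hat{g}$ is the unit round metric on $S^{n}$ and $\phi(\cdot,0)=\lvert z\rvert<3$. The boundary $\partial\Sigma=\{\phi=0\}$ and the \emph{axis} $\gamma\doteq\Sigma\cap\{y=0\}$ are geodesics at all times. We do not assume that the axis is minimizing. At time zero the sections of $\Sigma$ by planes parallel to the $z_{1}$-direction are concave curves of height less than $3$. Hence
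\begin{equation}\label{initialdistance}
d_{g(t)}(q,q')\leq d_{g(0)}(q,q')\leq\lvert\pi(q)-\pi(q')\rvert+6\qquad\text{for } q,q'\in\Sigma,
\end{equation}
and the same bound holds for the length of an arc of the axis.

The curvature is described by the Gauss curvature $K$ of $g_{\Sigma}$ and by
\[
B\doteq-\frac{\nabla^{2}_{\Sigma}\phi}{\phi},\qquad b\doteq\operatorname{tr}B,\qquad L\doteq\frac{1-\lvert\nabla\phi\rvert^{2}}{\phi^{2}}.
\]
If $e_{1},e_{2}$ diagonalize $B$ and $e_{3},\dots,e_{n+2}$ are tangent to $S^{n}$, then $\Rm$ is diagonal in the basis $e_{i}\wedge e_{j}$. Its eigenvalues are $K$, those of $B$, and $L$, and they are all nonnegative. In particular $\phi$ is concave on $\Sigma$. The Ricci tensor equals $Kg_{\Sigma}+nB$ on $T\Sigma$ and has the eigenvalue $\mu\doteq b+(n-1)L$ on $TS^{n}$. Therefore
\begin{equation}\label{phiequation}
R=2K+2nb+n(n-1)L,\qquad(\phi^{2})_{t}=-2\phi^{2}b-2(n-1)(1-\lvert\nabla\phi\rvert^{2}).
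\end{equation}
The functions $K,b,L$ extend continuously to $\{\phi=0\}$, where $b=K+L$. Thus
\begin{equation}\label{edge}
R\leq n(n+1)\,b\qquad\text{on }\{\phi=0\}.
\end{equation}

Let $\Box\doteq\partial_{t}-\Delta_{g(t)}$ and $u\doteq\log\phi$. Then $u_{t}=-\mu$, $\Box u=-(n-1)e^{-2u}$ and $L=e^{-2u}-\lvert\nabla u\rvert^{2}$. The Hessian of $u$ equals $-B-du\otimes du$ on $T\Sigma$ and $\lvert\nabla u\rvert^{2}g$ on $TS^{n}$. Differentiating the equation for $u$ in time, and using Bochner's formula, we find
\begin{align*}
\Box\mu&=2Kb+2n\lvert B\rvert^{2}+2(n-1)L\mu+2(K-\mu)\lvert\nabla u\rvert^{2}+2nB(\nabla u,\nabla u),\\
\Box L&=2(n-1)L^{2}+2\lvert B\rvert^{2}-4L\lvert\nabla u\rvert^{2}+4B(\nabla u,\nabla u).
\end{align*}
With $m\doteq K+(n-1)L$ it follows that on $\{\phi>0\}$
\begin{equation}\label{bequation}
\Box b=2\lvert B\rvert^{2}+2mb+2(m-b)\lvert\nabla u\rvert^{2}-2(n-2)B(\nabla u,\nabla u).
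\end{equation}

At the origin the Ricci tensor has the eigenvalue $\lambda_{y}=(n+1)K$ in the $y$-direction and the eigenvalue $\lambda_{z}=K+nL$ in the $z$-directions. We call $\lambda_{y}/\lambda_{z}$ the \emph{ratio} of the metric. These formulas show that at the origin
\begin{equation}\label{originalgebra}
\lambda_{z}\geq\frac{R}{2(n+1)},\qquad\text{and}\qquad\Rm>0\ \text{ if the ratio lies in }(0,1].
\end{equation}

\subsection{Basic estimates.}
By \cite{shi} there is $t_{\ast}\in(0,\tau(0))$ such that all our flows exist beyond $t_{\ast}$, with a universal curvature bound on $[0,t_{\ast}]$. The first lemma shows how an upper bound for $\phi$ drives the axis into the origin.

\begin{lemma}\label{axis}
Let $E\in\C$, $t<T(E)$ and $q\in\gamma$. If the arc of $\gamma$ from $\origin$ to $q$ has $g(t)$-length at least $D$, then
\[
\phi^{2}(q,0)>2(n-1)\,t\,(1-9D^{-2}).
\]
In particular $T(E)\leq\tau(1)$.
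\end{lemma}
\begin{proof}
The arc has length at least $D$ at all earlier times. As a function of arclength $s$ along $\gamma$, the radius $\phi$ is concave, nonnegative and zero at $s=0$. By reflection symmetry $\nabla\phi$ is tangent to $\gamma$. Hence $\lvert\nabla\phi\rvert\leq\phi/s\leq 3/D$ at $q$, and we integrate \eqref{phiequation}. The last assertion follows from \eqref{radiusbound} by letting $D\to\infty$.
\end{proof}

We shall use the following known results.
\begin{itemize}
\item[(A)] \emph{No local collapsing} (\cite{perelman}, \cite[Theorem 8.26]{techniques}). Since the initial geometry and $T(E)$ are uniformly bounded, there is a universal $\kappa>0$ such that the flows are $\kappa$-noncollapsed below a universal scale.
\item[(B)] \emph{The Harnack inequality} \cite{harnack}. Hamilton's matrix Harnack expression is nonnegative. In particular $tR(q,t)$ is nondecreasing in $t$ for each $q$.
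\item[(C)] \emph{Volume controls curvature} (\cite[Corollary 11.6]{perelman}, \cite[Corollary 45.1]{kleinerlott}). For each $w>0$ there is $C(w)$, depending also on $n$, such that if $r^{2}\leq t$ and $\Vol B_{g(t)}(q,r)\geq wr^{n+2}$, then $R(q,t)\leq C(w)r^{-2}$. This is the quantitative form of the vanishing of the asymptotic volume ratio.
\item[(D)] \emph{The theorem of Brendle and Naff} \cite{brendlenaff}. Consider a complete, noncompact, nonflat, $\kappa$-noncollapsed ancient solution of dimension at least four with bounded nonnegative curvature operator. If its isotropic curvatures are bounded below by a fixed positive multiple of $R$, then it is a shrinking round cylinder, a quotient of one, or the Bryant soliton.
\end{itemize}

Cylindrical regions evolve in the expected way, whatever happens far from them.

\begin{lemma}\label{cylinder}
Let $E_{j}\in\C$ and $q_{j}\in M_{E_{j}}$, and assume that $E_{j}-(\pi(q_{j}),0)\to\R^{2}\times\bar{B}_{r}$. Fix $t<\tau(r)$. Then the flows based at $q_{j}$ converge locally smoothly to the shrinking cylinder of initial radius $\rho(r)$, uniformly for times in $[0,t]\cap[0,T(E_{j}))$.
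\end{lemma}
\begin{proof}
The convergence holds at time zero. Suppose that it holds up to a time $t'\leq t$. For large $j$, the $g_{j}(t')$-balls of a small radius, depending only on $\tau(r)-t$, are then almost Euclidean at any bounded distance from $q_{j}$. Pseudolocality (\cite[Theorem 10.3]{perelman}, \cite{cty}) bounds the curvature there for a further time, and both the bound and the time depend only on $\tau(r)-t$. Any subsequential limit on the longer interval is complete with bounded curvature, so it is the shrinking cylinder by \cite{chenzhu}. Finitely many such steps prove the lemma.
\end{proof}

\section{Analysis of Ricci flow from convex hypersurfaces}
In this section $E_{j}\in\C$ is any sequence and $(M_{j},g_{j}(t))$ are the associated flows.

\subsection{Blow-up limits.}
The following is the argument of \cite[Theorem 11.7]{perelman}, which we include in the form we need.

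\begin{lemma}\label{compactness}
Let $q_{j}\in M_{j}$, $t_{j}\in[t_{\ast},T(E_{j}))$ and $\lambda_{j}\doteq R(q_{j},t_{j})$.
\begin{itemize}
\item[(i)] If $\lambda_{j}$ is bounded, then for each $D$ the curvature is uniformly bounded on $B_{g_{j}(t_{j})}(q_{j},D)\times[0,t_{j}]$.
\item[(ii)] If $\lambda_{j}\to\infty$, then the flows $(M_{j},\lambda_{j}g_{j}(t_{j}+t/\lambda_{j}),q_{j})$ subconverge on $(-\infty,0]$. The limit is complete, noncompact and $\kappa$-noncollapsed at all scales, has $\Rm\geq 0$, and satisfies the matrix Harnack inequality.
\end{itemize}
\end{lemma}
\begin{proof}
Let $r_{j}\in(0,1]$ be the largest radius for which $B_{g_{j}(t_{j})}(q_{j},r_{j})$ has at least half of the Euclidean volume. If $r_{j}$ stays away from zero, then the Bishop-Gromov inequality, (C) and (B) give the conclusion of (i). In particular $\lambda_{j}$ is bounded.

If $r_{j}\to 0$, the same results give $R\leq C(D)r_{j}^{-2}$ on $B_{g_{j}(t_{j})}(q_{j},Dr_{j})\times[t_{j}/2,t_{j}]$. By \cite{compactnessH} the flows rescaled by $r_{j}^{-2}$ subconverge to a limit with the properties listed in (ii). Its final time slice is complete, and so are the earlier ones since $\Ric\geq 0$. A flat limit would be Euclidean by noncollapsing, contrary to the choice of $r_{j}$. By the strong maximum principle $\lambda_{j}r_{j}^{2}$ therefore has a positive limit. In particular $\lambda_{j}\to\infty$, and both assertions follow.
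\end{proof}

We call a limit as in (ii) with $q_{j}=\origin$ a \emph{tip limit}. It inherits the action of $G$, an origin with $R(\origin,0)=1$, an axis and a ratio. We do not know a priori that its curvature is bounded, so we recall why Hamilton's rigidity argument \cite{eternal} applies.

\begin{lemma}\label{steady}
Suppose that a tip limit satisfies $\partial_{t}R(\origin,0)=0$. Then it is a steady soliton with $R\leq 1$. At time zero every unit speed geodesic $c$ issuing from $\origin$ satisfies
\begin{equation}\label{ricciintegral}
\int_{0}^{\infty}\Ric(\dot{c},\dot{c})\,ds\leq 1,
\end{equation}
with equality for the axis. If the ratio $\alpha$ lies in $(0,1)$, then the limit is a Lai soliton of ratio $\alpha$.
\end{lemma}
\begin{proof}
By the strong maximum principle \cite{fourmanifolds}, on a short interval $(-\delta,0]$ the limit is locally the product of a flat factor and a factor with $\Ric>0$. Let $V$ be the vector field tangent to the latter with $2\Ric(V)=-\nabla R$. It is $G$-invariant, so $V(\origin)=0$. The trace Harnack quantity
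\[
H\doteq\partial_{t}R+2\langle\nabla R,V\rangle+2\Ric(V,V)
\]
is nonnegative and vanishes at $(\origin,0)$. The pointwise evolution equation of $H$ (\cite{chowhamilton}; see also \cite[Chapter 10]{cln}) and the matrix Harnack inequality give
\[
\Box H\geq 4R_{ij}(\nabla_{k}V_{i}-R_{ki})(\nabla_{k}V_{j}-R_{kj})\geq 0.
\]
The strong maximum principle yields $H\equiv 0$ on $(-\delta,0]$, and hence $\nabla V=\Ric$. It follows that $R+\lvert V\rvert^{2}=1$ at time zero. By the Harnack inequality $R\leq 1$ at all earlier times, and by backward uniqueness \cite{kotschwar} the whole limit is the soliton flow.

Since $\frac{d}{ds}\langle V,\dot{c}\rangle=\Ric(\dot{c},\dot{c})$, we obtain \eqref{ricciintegral}. Along the axis $V=\psi\dot{\gamma}$ by symmetry, where $\psi_{s}=\Ric(\dot{\gamma},\dot{\gamma})$ and $\psi^{2}=1-R$. The soliton equation in the spherical directions reads $\mu=\psi\phi_{s}/\phi\leq 1/s$. Thus
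\[
R\leq 2K+2n\mu\leq 2\psi_{s}+\frac{2n}{s}.
\]
As $\psi_{s}$ is integrable, $\liminf_{s\to\infty}R=0$. Therefore $\psi\to 1$, which is the equality case.

If $0<\alpha<1$, then $\Rm>0$ everywhere by \eqref{originalgebra} and the strong maximum principle. The limit is then diffeomorphic to $\R^{n+2}$, and $V$ is a gradient because $\nabla V$ is symmetric.
\end{proof}

\subsection{Ricci flow with a thick summand.}
A flow with nonnegative curvature may lose its curvature bound at spatial infinity while it remains smooth \cite{cw}. The next result excludes this, under a hypothesis which survives the addition of any further convex set. It is our counterpart of the volume growth argument in \cite[Section 4.3]{digiovanni}.

\begin{proposition}\label{lifespan}
Let $r\in[0,1]$ and $t<\tau(r)$. There is $D_{0}=D_{0}(r,t)$ with the following property. Let $A$ be a compact convex set containing a translate of $\bar{B}^{2}_{D_{0}}\times\bar{B}^{n+1}_{r}$, and let $E=A+E'\in\C$ for some convex set $E'$. Then $T(E)>t$, and $\lvert\Rm\rvert\leq C(r,t,\diam A)$ on $M_{E}\times[0,t]$.
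\end{proposition}
\begin{proof}
Let $q\in\Sigma$. Then $E$ contains a translate of $\bar{B}^{2}_{D_{0}}\times\bar{B}^{n+1}_{r}$ whose centre is within distance $\diam A+2$ of $q$. By convexity and the symmetry $z\mapsto -z$, we may move the centre to $\{z=0\}$ without changing its projection. Let $q'\in\Sigma$ be the point with this projection.

The radius of the fibres of $\pi|_{E}$ is a concave function, with values in $[r,1]$ on the disc of radius $D_{0}$ about $\pi(q')$. Its gradient is therefore at most $2/D_{0}$ on the disc of half that radius. As $D_{0}\to\infty$, the sets $E-(\pi(q'),0)$ thus subconverge to $\R^{2}\times\bar{B}_{r'}$ with $r'\geq r$. By Lemma \ref{cylinder} we can fix $D_{0}$ and $w>0$, depending only on $r$ and $t$, such that $\Vol B_{g(t')}(q',1)\geq w$ whenever $t'\leq t$ and $t'<T(E)$.

By \eqref{initialdistance} the distance from $q$ to $q'$ is at most $\diam A+8$. The Bishop-Gromov inequality and (C) now bound $R(q,t')$ for $t'\geq t_{\ast}$. The bound is independent of $q$, so the flow extends beyond $t$.
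\end{proof}

We note that if $E_{j}\to E$ and the flows have uniformly bounded curvature on $[0,t]$, then by \cite{compactnessH,chenzhu} the flows based at the origin converge smoothly on $[0,t]$ to the flow of $E$. We refer to this as \emph{continuous dependence}.

\subsection{Ricci flow with bounded width.}
When $E$ is bounded in the $y$-direction, a pinching estimate keeps the flow away from $\R^{2}\times S^{n}$.

\begin{lemma}\label{pinching}
For each $W$ there is $\theta>0$ such that $b\geq\theta R$ on $M_{E}\times[t_{\ast},T(E))$ for all $E\in\C$ contained in $\{\lvert y\rvert\leq W\}$.
\end{lemma}
\begin{proof}
Suppose first that no such $\theta$ exists at time $t_{\ast}$. After translating in $x$ and passing to a limit we obtain a $G$-invariant flow on $[0,t_{\ast}]$ in which $\phi$ is bounded and $b$ vanishes at some point at time $t_{\ast}$. Because of the bound on $y$, the set $\{\phi=0\}$ is not empty in the limit, and there $\lvert\nabla\phi\rvert=1$. If $b(\cdot,0)$ vanished identically, $\nabla\phi$ would be a parallel unit field on $\Sigma$ and $\phi$ would be unbounded. So $b(\cdot,0)\not\equiv 0$. By \eqref{bequation} we have $\Box b\geq-2(n-1)\lvert\nabla u\rvert^{2}b$. The strong maximum principle gives $b>0$ on $\{\phi>0\}$ and $R>0$ everywhere at time $t_{\ast}$. In view of \eqref{edge} this is a contradiction.

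We may therefore fix $0<\theta\leq 1/(n(n+2))$ such that $Z\doteq b-\theta R\geq 0$ at time $t_{\ast}$. By \eqref{edge} the set $\{Z<0\}$ lies in $\{\phi>0\}$. On this set $m\geq nb$, because $R\leq nm+2nb$. Hence the sum of the last two terms of \eqref{bequation} is nonnegative there. Moreover
\[
\lvert\Ric\rvert^{2}=2K^{2}+2nKb+n^{2}\lvert B\rvert^{2}+n\mu^{2}\leq mR+n^{2}\lvert B\rvert^{2}+nb^{2}\leq mR+n(n+2)\lvert B\rvert^{2}.
\]
Since $\Box R=2\lvert\Ric\rvert^{2}$, we get $\Box Z\geq 2mZ$ on $\{Z<0\}$. Both $Z$ and $m$ are bounded on compact time intervals, so $Z\geq 0$ by the maximum principle.
\end{proof}

\begin{corollary}\label{bryantlimit}
Suppose that the sets $E_{j}$ lie in a fixed slab $\{\lvert y\rvert\leq W\}$. Then every tip limit with $\partial_{t}R(\origin,0)=0$ is the Bryant soliton, based at its tip.
\end{corollary}
\begin{proof}
We claim that, for some $\theta'>0$, the flows satisfy $L\geq\theta'R$ wherever $R\geq 1/\theta'$. Otherwise Lemmas \ref{compactness} and \ref{pinching} give an ancient limit with $\Rm\geq 0$ whose curvature operator at the base point has the diagonal form described in Section 2.1, with $L=0$ and $b\geq\theta$. The bivector $e_{3}\wedge e_{4}$ is then a null vector of $\Rm$. The evolution equation of the curvature operator \cite{fourmanifolds} forces $\Rm^{2}+\Rm^{\#}$ to vanish on it. However, the value of this form on $e_{3}\wedge e_{4}$ is a positive multiple of $\lvert B\rvert^{2}$. This proves the claim.

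Let $e_{2}$ correspond to the larger eigenvalue of $B$, which is at least $\theta R/2$. At points of large curvature we obtain $\Rm\geq\min\{\theta/2,\theta'\}R\,\Pi$, where $\Pi$ is the projection onto $\Lambda^{2}(e_{1}^{\perp})$. Now $\Pi$ is the curvature operator of $\R\times S^{n+1}$, which has positive isotropic curvature. So the isotropic curvatures of the tip limit are bounded below by a positive multiple of $R$. By Lemma \ref{steady} the limit is steady, and its scalar curvature is largest at $\origin$. The conclusion follows from (D).
\end{proof}

\section{Blow-up of Ricci flow along a long cone}
Throughout this section $A\subset\{x\geq 0\}$ is a fixed compact convex $G$-invariant set containing $0$, with $r_{0}\doteq\max_{A}\lvert z\rvert<1$. We also fix $h\in(0,1-r_{0}]$. Define the cone of length $v$ and width $\ell$
\[
P(\ell,v)\doteq\left\{0\leq x\leq v,\ \ \frac{y^{2}}{\ell^{2}}+\frac{\lvert z\rvert^{2}}{h^{2}}\leq\frac{x^{2}}{v^{2}}\right\},
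\]
and let $E(\ell,v)\doteq A+P(\ell,v)+\Gamma\in\C$. We work on the time intervals
\[
J\doteq\bigl(\tau(r_{0}),\tau(r_{0}+\tfrac{3}{4}h)\bigr),\qquad I\doteq\bigl[\tau(r_{0}+\tfrac{1}{4}h),\tau(r_{0}+\tfrac{1}{2}h)\bigr],
\]
and we define $\xi:J\to(0,3/4)$ by $\tau(r_{0}+h\xi(t))=t$. The function $\xi$ is smooth and $\xi'>0$. It will turn out that at time $t$ the tip has advanced to $x\approx\xi(t)v$.

Apply Proposition \ref{lifespan} with $r=r_{0}+\frac{7}{8}h$ and $t=\sup J$. There is $\ell_{\ast}\geq 1$ such that $A+P(\ell,v)$ contains a translate of $\bar{B}^{2}_{D_{0}}\times\bar{B}^{n+1}_{r}$ whenever $\ell,v\geq\ell_{\ast}$, which we assume from now on. Thus
\begin{equation}\label{protected}
\begin{gathered}
\text{the flows of all sets } A+P(\ell,v)+E'\in\C \text{ exist on } [0,\sup J],\\
\text{with a curvature bound independent of the convex set } E'.
\end{gathered}
\end{equation}
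The bound is locally uniform in $(\ell,v)$. Given sequences $\ell_{j},v_{j}$, we write $E_{j}\doteq E(\ell_{j},v_{j})$ and $\Lambda_{j}(t)\doteq R_{g_{j}(t)}(\origin)$.

\subsection{The speed of the tip.}

\begin{lemma}\label{diverges}
If $v_{j}\to\infty$, then $\Lambda_{j}\to\infty$ locally uniformly on $J$, and $\Lambda_{j}'/\Lambda_{j}^{2}\to 0$ in $L^{1}_{\mathrm{loc}}(J)$.
\end{lemma}
\begin{proof}
Suppose that $\Lambda_{j}(t)$ is bounded along a subsequence, for some $t\in J$. Fix $D$ and let $q_{j}$ be the endpoint of the arc of the axis which starts at $\origin$ and has $g_{j}(t)$-length $D$. By Lemma \ref{compactness}(i) this arc has bounded length at time zero too. The points of $E_{j}$ satisfy $\lvert z\rvert\leq r_{0}+hx/v_{j}$, so \eqref{radiusbound} gives $\limsup\phi(q_{j},0)\leq\rho(r_{0})$. As $t>\tau(r_{0})$, this contradicts Lemma \ref{axis} when $D$ is large.

By (B) the divergence is locally uniform, and $\lvert\Lambda_{j}'\rvert\leq\Lambda_{j}'+2\Lambda_{j}/t$. Hence for $[t_{1},t_{2}]\subset J$
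\[
\int_{t_{1}}^{t_{2}}\frac{\lvert\Lambda_{j}'\rvert}{\Lambda_{j}^{2}}\,dt\leq\frac{1}{\Lambda_{j}(t_{1})}+\int_{t_{1}}^{t_{2}}\frac{2\,dt}{t\Lambda_{j}}\longrightarrow 0.\qedhere
\]
\end{proof}

Lemma \ref{diverges} makes the tip limits steady at most times. This is not enough for us, since the ratio could pass from $0$ to $1$ during the exceptional ones. To remove the exceptions we measure distances.

\begin{lemma}\label{noshortcut}
Let $\ell_{j},v_{j}\to\infty$, $t\in J$ and $\delta>0$. Suppose that $q_{j},q_{j}'\in\Sigma$ satisfy $\phi^{2}(\cdot,0)\geq 2(n-1)t+2\delta$. Then the curvature is uniformly bounded on the unit balls about $q_{j}$ during $[0,t]$, and
\[
d_{g_{j}(t)}(q_{j},q_{j}')\geq(1-o(1))\,\lvert\pi(q_{j})-\pi(q_{j}')\rvert.
\]
\end{lemma}
\begin{proof}
Let $U_{j}\doteq\Sigma\cap\{\phi^{2}(\cdot,0)\geq 2(n-1)t+\delta\}$ and take any $p_{j}\in U_{j}$. Since $t>\tau(r_{0})$, \eqref{radiusbound} gives a point of $E_{j}$ within distance $2$ of $p_{j}$ with $\lvert z\rvert\geq r_{0}+\delta'$, for a fixed $\delta'>0$. So $P(\ell_{j},v_{j})+\Gamma$ has a point with $\lvert z\rvert\geq\delta'$ at bounded distance from $p_{j}$. The fibre of this set over $(x,y)$ has radius
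\begin{equation}\label{fibreradius}
h\sqrt{\min\{x/v_{j},1\}^{2}-y^{2}/\ell_{j}^{2}},
\end{equation}
and the gradient of \eqref{fibreradius} tends to zero uniformly where its value is at least $\delta'/2$. Hence $E_{j}-(\pi(p_{j}),0)$ subconverges to $\R^{2}\times\bar{B}_{r}$, where $r-r_{0}$ is the limit of \eqref{fibreradius} at $\pi(p_{j})$. By the definition of $U_{j}$ we have $\tau(r)>t$. Lemma \ref{cylinder} gives the curvature bound and shows that, uniformly on $U_{j}$,
\[
g_{\Sigma}(t)=(1+o(1))\,g_{\Sigma}(0),\qquad\phi^{2}(\cdot,t)=\phi^{2}(\cdot,0)-2(n-1)t+o(1).
\]

The orbit projection onto $\Sigma$ does not increase lengths, so $q_{j}$ and $q_{j}'$ are joined by a minimizing $g_{j}(t)$-geodesic in $\Sigma$. It does not touch the geodesic $\partial\Sigma$. By concavity $\phi^{2}(\cdot,t)\geq 2\delta-o(1)$ along it, whereas $\phi^{2}(\cdot,t)=\delta+o(1)$ on $\partial U_{j}$. It therefore stays in $U_{j}$, and the estimate follows.
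\end{proof}

Let $p_{j}(\zeta)$ be the point of the axis with $x=\zeta v_{j}$, where $0<\zeta\leq 1$. If $\ell_{j},v_{j}\to\infty$, then $\phi(p_{j}(\zeta),0)\to\rho(r_{0}+h\zeta)$ by \eqref{fibreradius}. From Lemma \ref{axis} we deduce that
\begin{equation}\label{swallowed}
\text{the arc of }\gamma\text{ from }\origin\text{ to }p_{j}(\zeta)\text{ has bounded }g_{j}(t)\text{-length if }\zeta<\xi(t).
\end{equation}

\begin{proposition}\label{speed}
If $\ell_{j},v_{j}\to\infty$, then $\sqrt{\Lambda_{j}}/v_{j}\to\xi'$ locally uniformly on $J$. Consequently, for any times $t_{j}\in I$, every tip limit satisfies $\partial_{t}R(\origin,0)=0$.
\end{proposition}
\begin{proof}
Let $l_{j}(t)$ be the length of the arc of the axis from $\origin$ to $p_{j}(1)$, and let $d_{j}(t)\leq l_{j}(t)$ be the distance between these two points. The first will bound $\Lambda_{j}$ from above and the second from below.

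\begin{claim}\label{claimlengths}
Both $l_{j}(t)/v_{j}$ and $d_{j}(t)/v_{j}$ converge to $1-\xi(t)$ for every $t\in J$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claimlengths}]
Let $\zeta\in(\xi(t),1]$. By \eqref{swallowed} and \eqref{initialdistance}, the arc from $\origin$ to $p_{j}(\zeta)$ has $g_{j}(t)$-length at most $(\zeta-\xi(t)+o(1))v_{j}$. For $\zeta=1$ this is the required upper bound for $l_{j}$. By Lemma \ref{noshortcut} the distance from $p_{j}(\zeta)$ to $p_{j}(1)$ is at least $(1-\zeta-o(1))v_{j}$. The triangle inequality gives the lower bound for $d_{j}$ as $\zeta\searrow\xi(t)$.
\end{proof}

We have $-l_{j}'=\int\Ric(\dot{\gamma},\dot{\gamma})\,ds$, integrated over the arc. Similarly, for almost every $t$, we have $-d_{j}'=\int\Ric(\dot{c},\dot{c})\,ds$ for a minimizing geodesic $c$ from $\origin$ to $p_{j}(1)$. Apply the second variation formula to $c$, with the piecewise linear cutoff which equals one on $[s_{0},d_{j}-1]$. Since the curvature is bounded near $p_{j}(1)$, we obtain
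\begin{equation}\label{secondvariation}
0\leq-d_{j}'\leq\int_{0}^{s_{0}}\Ric(\dot{c},\dot{c})\,ds+\frac{n+1}{s_{0}}+C\qquad\text{for }0<s_{0}\leq 1.
\end{equation}
Fix a compact subinterval of $J$. By Lemmas \ref{diverges} and \ref{compactness}(ii), the metrics $\Lambda_{j}(t)g_{j}(t)$ have uniformly bounded geometry near $\origin$. From \eqref{originalgebra}, and from \eqref{secondvariation} with $s_{0}=\Lambda_{j}^{-1/2}$, we get for large $j$
\begin{equation}\label{rough}
-l_{j}'\geq C^{-1}\sqrt{\Lambda_{j}},\qquad -d_{j}'\leq C\sqrt{\Lambda_{j}}.
\end{equation}
The first inequality, Claim \ref{claimlengths} and the monotonicity of $t\Lambda_{j}$ show that $\sqrt{\Lambda_{j}}/v_{j}$ is locally uniformly bounded on $J$. By Helly's theorem a subsequence converges pointwise to a function $\omega$, with $\sqrt{t}\,\omega$ nondecreasing.

By Lemma \ref{diverges} we may also assume that $\Lambda_{j}'/\Lambda_{j}^{2}\to 0$ at almost every $t$. At such a time all tip limits satisfy the hypothesis of Lemma \ref{steady}. The equality case of \eqref{ricciintegral} gives the first inequality below. The second follows from \eqref{ricciintegral} and \eqref{secondvariation}, by taking $s_{0}=D\Lambda_{j}^{-1/2}$ and letting $D\to\infty$:
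\[
\liminf_{j\to\infty}\frac{-l_{j}'(t)}{\sqrt{\Lambda_{j}(t)}}\geq 1,\qquad\limsup_{j\to\infty}\frac{-d_{j}'(t)}{\sqrt{\Lambda_{j}(t)}}\leq 1.
\]
We integrate over $[t_{1},t_{2}]\subset J$ and use Fatou's lemma in both directions, which \eqref{rough} allows. By Claim \ref{claimlengths},
\[
\int_{t_{1}}^{t_{2}}\omega\,dt\leq\lim_{j\to\infty}\frac{l_{j}(t_{1})-l_{j}(t_{2})}{v_{j}}=\xi(t_{2})-\xi(t_{1})=\lim_{j\to\infty}\frac{d_{j}(t_{1})-d_{j}(t_{2})}{v_{j}}\leq\int_{t_{1}}^{t_{2}}\omega\,dt.
\]
Hence $\omega=\xi'$ almost everywhere, and then everywhere by monotonicity. The limit does not depend on the subsequence. Pointwise convergence of monotone functions to a continuous function is locally uniform, so the first assertion is proved.

As $\xi'$ is continuous and positive, it follows that $\Lambda_{j}(t_{j}+t/\Lambda_{j}(t_{j}))/\Lambda_{j}(t_{j})\to 1$ for each fixed $t\leq 0$. Thus $R(\origin,t)\equiv 1$ in every tip limit.
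\end{proof}

\subsection{Narrow cones and wide cones.}

\begin{lemma}\label{narrow}
Fix $\ell\geq\ell_{\ast}$. There are times $t_{v}\in I$ such that the flows of $E(\ell,v)$, rescaled at $(\origin,t_{v})$, converge to the $(n+2)$-dimensional Bryant soliton as $v\to\infty$. In particular the ratio at time $t_{v}$ tends to $1$.
\end{lemma}
\begin{proof}
Let $t_{v}$ minimize $\lvert\partial_{t}R\rvert/R^{2}$ at the origin over $I$. By Lemma \ref{diverges} the minimum tends to zero and $R(\origin,t_{v})\to\infty$. The sets $E(\ell,v)$ lie in a fixed slab, so Corollary \ref{bryantlimit} identifies every subsequential limit.
\end{proof}

\begin{lemma}\label{wide}
Fix $\varepsilon>0$ and $t\in I$. As $v\to\infty$ the flows of $E(\varepsilon v,v)$, rescaled at $(\origin,t)$, converge to the product of $\R$ with the $(n+1)$-dimensional Bryant soliton. In particular the ratio at time $t$ tends to $0$.
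\end{lemma}
\begin{proof}
Consider a tip limit along $v_{j}\to\infty$, and write $\xi\doteq\xi(t)\in[1/4,1/2]$. For small $\delta>0$ let $q_{j}^{\pm}\in\Sigma$ be the points with
\[
\pi(q_{j}^{\pm})=v_{j}\bigl(\xi+\delta^{2},\pm\tfrac{1}{2}\varepsilon\delta\bigr).
\]
We have $(\xi+\delta^{2})^{2}-\delta^{2}/4>\xi^{2}$. By \eqref{fibreradius} these points satisfy the hypothesis of Lemma \ref{noshortcut}, with a suitable constant, so
\[
d_{g_{j}(t)}(q_{j}^{+},q_{j}^{-})\geq(\varepsilon\delta-o(1))v_{j}.
\]
On the other hand, by going through $p_{j}(\xi-\delta^{2})$ and using \eqref{swallowed} and \eqref{initialdistance}, we find
\[
d_{g_{j}(t)}(\origin,q_{j}^{+})=d_{g_{j}(t)}(\origin,q_{j}^{-})\leq\bigl(\tfrac{1}{2}\varepsilon\delta+2\delta^{2}+o(1)\bigr)v_{j}.
\]
The comparison angle at $\origin$ of this triangle therefore tends to a straight angle if we let $j\to\infty$ and then $\delta\to 0$. After rescaling, its sides tend to infinity. By Toponogov's theorem the tip limit contains a line through $\origin$, so it splits off a line. By \eqref{originalgebra} this line points in the $y$-direction.

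The other factor is noncompact, nonflat and rotationally symmetric about $\origin$. It is a steady soliton by Proposition \ref{speed} and Lemma \ref{steady}, and hence it is the Bryant soliton \cite{bryant}.
\end{proof}

\begin{proposition}\label{stage}
Let $\varepsilon>0$ and $\alpha\in[0,1]$. There are $\ell_{j},v_{j}\to\infty$ with $\ell_{j}\leq\varepsilon v_{j}$, and times $t_{j}\in I$, such that $\Lambda_{j}(t_{j})\to\infty$ and the flows of $E(\ell_{j},v_{j})$, rescaled at $(\origin,t_{j})$, converge to a soliton of ratio $\alpha$ of the type listed in Theorem \ref{main}.
\end{proposition}
\begin{proof}
For $\alpha=0$ this is Lemma \ref{wide}. For $\alpha=1$ it follows from Lemma \ref{narrow} by a diagonal argument. Let $0<\alpha<1$. For each integer $j\geq\ell_{\ast}$ these two lemmas provide $v_{j}\geq\max\{j,j/\varepsilon\}$ such that the flow of $E(j,v_{j})$ has ratio greater than $\alpha$ at some time in $I$, while the flow of $E(\varepsilon v_{j},v_{j})$ has ratio less than $\alpha$ at some time in $I$.

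By \eqref{protected} and continuous dependence, the ratio of the flow of $E(\ell,v_{j})$ at time $t$ is a continuous function of $(\ell,t)\in[j,\varepsilon v_{j}]\times I$. So it equals $\alpha$ at some $(\ell_{j},t_{j})$. By Lemmas \ref{diverges} and \ref{compactness} a subsequence has a tip limit. By Proposition \ref{speed} and Lemma \ref{steady} this limit is a Lai soliton of ratio $\alpha$.
\end{proof}

\section{Ricci flow with a continuum of singularity models}
We now add infinitely many cones, each so thin that it does not disturb what the previous ones have produced. For $\varepsilon>0$ let $N_{\varepsilon}\doteq\{\lvert y\rvert\leq\varepsilon x,\ \lvert z\rvert\leq\varepsilon x\}$. This closed convex cone contains $P(\ell,v)$ whenever $1\leq\ell\leq\varepsilon v$, and it converges to $\Gamma$ as $\varepsilon\to 0$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $T\doteq\tau(1)$ and $r_{i}\doteq 1-2^{-i}$. Let $(\alpha_{i})_{i\geq 1}$ be a sequence in $[0,1]$ in which every rational number of this interval occurs infinitely often. Set $A_{0}\doteq\{0\}$ and $\varepsilon_{0}\doteq 1$.

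Suppose that $A_{i-1}$ and $\varepsilon_{i-1}$ have been chosen, with $\max_{A_{i-1}}\lvert z\rvert=r_{i-1}$. Apply Proposition \ref{stage} with $A=A_{i-1}$, $h=r_{i}-r_{i-1}$, $\varepsilon=\varepsilon_{i-1}$ and $\alpha=\alpha_{i}$. A sufficiently late term of the resulting sequence gives a cone $P_{i}\subset N_{\varepsilon_{i-1}}$ and a time $t_{i}\in(\tau(r_{i-1}),\tau(r_{i}))$ with the following properties. Let $A_{i}\doteq A_{i-1}+P_{i}$. At $(\origin,t_{i})$ the flow of $A_{i}+\Gamma$ satisfies
\begin{itemize}
\item[(a)] $(T-t_{i})R>i$ and $\lvert\partial_{t}R\rvert<R^{2}/i$;
\item[(b)] the ratio differs from $\alpha_{i}$ by less than $1/i$;
\item[(c)] if $\alpha_{i}\in\{0,1\}$, then the rescaled metric is at distance less than $1/i$, in $C^{i}$ on the ball of radius $i$, from the corresponding soliton in Theorem \ref{main}.
\end{itemize}
These conditions are open. By \eqref{protected}, the flows of all sets $A_{i}+E'\in\C$ have a common curvature bound on $[0,t_{i}]$. By continuous dependence we can therefore choose $\varepsilon_{i}\in(0,\varepsilon_{i-1}]$ such that (a), (b) and (c) hold for the flow of every $A_{i}+E'\in\C$ with $E'$ convex and $\Gamma\subset E'\subset N_{\varepsilon_{i}}$. This completes the inductive step.

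Let $E\in\C$ be the closure of the increasing union of the sets $A_{i}+\Gamma$. Since $A_{i}$ is compact, for every $i$ we have $E=A_{i}+E_{i}'$, where $E_{i}'$ is the closure of $\bigcup_{k>i}(P_{i+1}+\dots+P_{k}+\Gamma)$. Moreover $\Gamma\subset E_{i}'\subset N_{\varepsilon_{i}}$. Hence the flow of $E$ has bounded curvature on each interval $[0,t_{i}]$ and satisfies (a), (b) and (c) for all $i$. As $t_{i}\nearrow T$, condition (a) shows that $T(E)=T$ and that the singularity is of Type-II.

The singularity is global. Indeed, if $R(q,t_{i})$ were bounded along a subsequence for some $q$, then so would be $R(\origin,t_{i})$, by Lemma \ref{compactness}(i). Together with (B) this gives $R(q,t)\to\infty$ as $t\nearrow T$.

Now let $\alpha\in[0,1]$. Choose a subsequence along which $\alpha_{i}\to\alpha$, with $\alpha_{i}=\alpha$ if $\alpha\in\{0,1\}$. By Lemma \ref{compactness} we may assume that the flows rescaled at $(\origin,t_{i})$ converge to a tip limit. By (a) and Lemma \ref{steady} the limit is a steady soliton, and by (b) its ratio is $\alpha$. If $0<\alpha<1$ it is a Lai soliton, again by Lemma \ref{steady}. If $\alpha\in\{0,1\}$ it is identified by (c).

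Finally, by (b) and \eqref{originalgebra} we have $\Rm>0$ at $(\origin,t_{i})$ for some $i$. By the strong maximum principle $\Rm>0$ everywhere at all later times. The metric at any such time is an initial metric with the required properties.
\end{proof}

\begin{remark}
We do not use or prove that a Lai soliton is determined by its ratio up to scaling, and our argument does not rely on the existence theorem in \cite{lai}. If this uniqueness holds, as is expected in \cite{haslhofer} for dimension four, then every soliton constructed by Lai is a singularity model of the flow in Theorem \ref{main}.
\end{remark}

\begin{remark}
Noncompactness is used in an essential way, since it lets us change the flow close to time $T$ with little effect on its past. We do not know whether a Lai soliton can be a singularity model on a closed manifold, nor whether there is a flow whose blow-ups converge to one given Lai soliton along all sequences of times.
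\end{remark}

\end{document}
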